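\documentclass[10pt]{amsart}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sim}{\operatorname{Sim}}
\newcommand{\lab}{\operatorname{lab}}

\title{Self-Similarities of Interval Exchanges and Translation Flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine whether a weakly mixing interval exchange transformation can be measurably isomorphic to its square. It cannot: an ergodic interval exchange which is isomorphic to its $k^{\text{th}}$ power for some $|k|\geq 2$ has discrete spectrum.

This follows from a theorem about flows. If an ergodic translation flow does not have discrete spectrum and is isomorphic to its rescaling by $s>1$, then $s$ is an algebraic unit of bounded degree, and the positive scales of self-similarity form a cyclic group. No Diophantine condition is imposed, and the results hold for all measurable factors.
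\end{abstract}

\maketitle

\section{Introduction}

Cut $[0,1)$ into finitely many intervals and reassemble them in a different order. The resulting bijection is called an interval exchange transformation (IET). We will be concerned with these maps up to measure-theoretic isomorphism.

\begin{defi}\label{defi:iet}
Let $0=\beta_0<\beta_1<\dots<\beta_m=1$ and let $I_a=[\beta_{a-1},\beta_a)$. An \textit{$m$-IET} is a bijection $T$ of $[0,1)$ whose restriction to each $I_a$ is a translation. We equip $[0,1)$ with Lebesgue measure.
\end{defi}

Nothing is lost by using Lebesgue measure. If $\nu$ is another non-atomic invariant probability measure, then $x\mapsto\nu([0,x))$ is an isomorphism onto an exchange of at most $m$ intervals with Lebesgue measure.

Can a weakly mixing IET be isomorphic to its square? As far as we know, this question goes back to Bufetov. Chaika and Eskin showed that the positive powers of almost every $3$-IET are pairwise disjoint \cite[Appendix~B]{CE}, but a result about typical parameters leaves room for exceptional examples. We show that there are none, for any number of intervals. Recall that a system has \textit{discrete spectrum} if its eigenfunctions span $L^2$.

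\begin{thm}\label{thm:square}
Let $T$ be an ergodic IET and let $k$ be an integer with $|k|\geq2$. If $T$ is isomorphic to $T^k$, then $T$ has discrete spectrum. In particular, no weakly mixing IET is isomorphic to its square.
\end{thm}

The corresponding question in continuous time is the self-similarity problem of Fr\k{a}czek and Lema\'nczyk \cite{FL}. Given a measure-preserving flow $\rho=(\rho_t)$ and $s>0$, let $\rho^{(s)}$ be the flow $(\rho_{st})$. Let $\Sim(\rho)$ be the multiplicative group of all $s>0$ for which $\rho^{(s)}$ is isomorphic to $\rho$.

\begin{defi}\label{defi:flow}
Let $T$ be an $m$-IET and let $h>0$ be constant on each $I_a$. Let $X=\{(x,u):0\leq u<h(x)\}$, with normalized Lebesgue measure $\mu$. The flow $\varphi$ on $X$ increases $u$ at unit speed, with $(x,h(x))$ identified with $(Tx,0)$. We call $\varphi$ a \textit{translation flow on $m$ intervals}.
\end{defi}

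Every ergodic directional flow on a closed translation surface, or in a rational polygonal billiard, has this form.

\begin{thm}\label{thm:cyclic}
Let $\varphi$ be an ergodic translation flow on $m$ intervals which does not have discrete spectrum. Then $\Sim(\varphi)$ is trivial or infinite cyclic. Every $s>1$ in $\Sim(\varphi)$ is an algebraic unit of degree at most $m$, and no Galois conjugate of $s$ has modulus greater than $s$.
\end{thm}

Both theorems are special cases of Theorem \ref{thm:main} below.

\section{Self-Similar Factors}

In this section we review earlier work, state the main theorem, and derive its consequences.

For general flows there is no arithmetic restriction on $\Sim(\rho)$. Danilenko and Ryzhikov realized every countable group of scales, as well as some uncountable proper subgroups \cite{DR}. For translation flows in arbitrary directions, the best result known to us is that of Fr\k{a}czek and Lema\'nczyk: if $\varphi$ is weakly mixing, then $\Sim(\varphi)$ has Lebesgue measure zero \cite{FL}. Absence of self-similarities, or disjointness of rescalings, has been proved for several classes of surface flows under Diophantine or almost-everywhere hypotheses \cite{FL,Kulaga,BK,BU}.

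Self-similar translation flows do exist. An affine pseudo-Anosov map with stretch factor $s$ conjugates the flow in its expanding direction to the rescaling of that flow by $s$. This flow is weakly mixing when $s$ is not a Pisot number \cite{Solomyak}, so the infinite cyclic case of Theorem \ref{thm:cyclic} occurs. Stretch factors are units whose conjugates lie in the annulus $1/s\leq|z|\leq s$ \cite{Fried}. Theorem \ref{thm:cyclic} says that the unit property and the upper bound survive when the conjugacy is only measurable. IETs with discrete spectrum are more flexible. For instance, Guenais and Parreau constructed $3$-IETs which are isomorphic to odometers \cite{GP}.

\begin{thm}\label{thm:main}
Let $\varphi$ be an ergodic translation flow on $m$ intervals and let $s>1$. Suppose that for every $n$ there is a flow $\rho$, not having discrete spectrum, such that $\rho^{(s^j)}$ is a factor of $\varphi$ for all integers $j$ with $|j|\leq n$. Then $s$ is an algebraic unit of degree at most $m$, and no Galois conjugate of $s$ has modulus greater than $s$.
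\end{thm}

\begin{cor}\label{cor:factor}
Let $\varphi$ be as above, let $\rho$ be a factor of $\varphi$ which does not have discrete spectrum, and let $s>1$. If $\rho^{(s)}$ is a factor of $\rho$, then $s$ satisfies the conclusion of Theorem \ref{thm:main}.
\end{cor}
\begin{proof}
By induction $\rho^{(s^i)}$ is a factor of $\varphi$ for every $i\geq0$. For a given $n$, the flow $\rho^{(s^n)}$ therefore satisfies the hypothesis of Theorem \ref{thm:main}.
\end{proof}

\noindent\textit{Proof of Theorem \ref{thm:cyclic}.} The second assertion is Corollary \ref{cor:factor} with $\rho=\varphi$. Only finitely many algebraic integers of degree at most $m$ have all their conjugates in the disc of radius $2$. Hence $\Sim(\varphi)\cap(1,2]$ is finite, and $\Sim(\varphi)$ is a discrete subgroup of the positive reals. \qed
\vspace{5pt}

Theorem \ref{thm:square} is contained in the next statement.

\begin{cor}\label{cor:maps}
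Let $S$ be a factor of an ergodic IET and let $|k|\geq2$. If $S^k$ is a factor of $S$, then $S$ has discrete spectrum.
\end{cor}
\begin{proof}
Let $Q$ be a measure-preserving map with $QS=S^kQ$. Replacing $Q$ by $Q^2$ and $k$ by $k^2$, we may assume that $k\geq2$. Let $\rho$ be the suspension of $S$ with roof $1$. It is a factor of an ergodic translation flow. The map
\begin{equation}\label{eq:inflate}
(z,u)\mapsto\rho_{ku}(Qz,0)
\end{equation}
preserves measure and intertwines $\rho_t$ with $\rho_{kt}$, so $\rho^{(k)}$ is a factor of $\rho$. Since $k$ is not a unit, Corollary \ref{cor:factor} shows that $\rho$ has discrete spectrum. So does $S$, which is a factor of $\rho_1$.
\end{proof}

\begin{cor}\label{cor:morse}
If the subshift of a primitive substitution of constant length $k\geq2$ is a measurable factor of an ergodic IET, then it has discrete spectrum. In particular, the Thue--Morse system is not a factor of any ergodic IET.
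\end{cor}
\begin{proof}
Let $S$ be the shift and let $Q$ be the substitution map, so that $QS=S^kQ$. The map \eqref{eq:inflate} intertwines $\rho_t$ with $\rho_{kt}$. It preserves measure because $\rho$ is uniquely ergodic, and we conclude as before. For unique ergodicity, and for the continuous component in the Thue--Morse spectrum, see \cite{Queffelec}.
\end{proof}

Applying Theorem \ref{thm:square} to $T^p$ shows that $T^p$ and $T^q$ are not isomorphic if $T$ is weakly mixing, $0<p<q$ and $p$ divides $q$. We do not settle the case in which $p$ does not divide $q$.

Here is the plan of the proof of Theorem \ref{thm:main}. Consider a function which varies on a long time scale $M$ and which can be read from the itinerary on a window of length $O(M)$. The rate at which it crosses a given level is a sum of widths of cylinders. (The same principle underlies gap labelling \cite{Bellissard}.) In the third section we show that the relevant widths generate a finitely generated group as $M\to\infty$. In the fourth section we use continuous spectrum to build a suitable function on the factor $\rho$. Reading this function through the different factor maps multiplies its crossing rate by the powers of $s$, and in the fifth section we conclude that all of these multiples lie in one finitely generated group.

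From now on $\varphi$, $T$, $h$ and $s$ are fixed. After rescaling time, we may assume that $\int h=1$, so that $d\mu=dx\,du$. Since $T$ is ergodic, no power $T^k$ with $k\geq1$ is the identity on an interval.

\section{Widths of Cylinders}

The \textit{name} of $x$ is the sequence $(z_i(x))_{i\in\Z}$ defined by $T^ix\in I_{z_i(x)}$. For a word $w$ of length $|w|=N$, the \textit{cylinder} $[w]$ is the set of $x$ with $z_0(x)\cdots z_{N-1}(x)=w$. We only consider words with nonempty cylinders. The following facts are immediate by induction on $N$.
\begin{itemize}
\item The cylinder $[w]$ is a half-open interval, on which $T^i$ is a translation for $0\leq i\leq N$. We call its length $\lambda(w)$ the \textit{width} of $w$.
\item The left endpoint of $[w]$ is $T^{-i}\beta_a$ for some $0\leq i<N$ and $0\leq a<m$.
\item The number of words increases by at most $m-1$ when $N$ increases by one.
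\end{itemize}
Let $R(w)$ be the least $t\geq1$ such that $T^t[w]$ meets $[w]$. A \textit{period} of $w$ is an integer $t\geq 1$ such that any two letters of $w$ at distance $t$ agree. Then $R(w)$ is a period of $w$.

The next lemma is a form of Boshernitzan's argument with Rauzy graphs \cite{Bosh}.

\begin{lem}\label{lem:towers}
Let $N\geq2$.
\begin{enumerate}[(1)]
\item The cylinders of length $N$ are the levels of at most $3m$ disjoint towers $[w],T[w],\dots,T^{k-1}[w]$.
\item There are at most $m$ words of length $N$ such that the width of any word of length $N$ is a combination of their widths with coefficients in $\{0,\pm1\}$.
\end{enumerate}
\end{lem}
\begin{proof}
Form a directed graph whose vertices are the words of length $N-1$, with an edge from the prefix to the suffix of each word of length $N$. It is connected by ergodicity, and it has at most $m-1$ more edges than vertices. At each vertex $v$, the widths of the incoming edges add up to $\lambda(v)$, and so do those of the outgoing edges. The widths are therefore determined, with coefficients in $\{0,\pm1\}$, by the widths of the edges outside a spanning tree. This proves (2).

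Call a vertex special if its in-degree or out-degree exceeds one. There are at most $2(m-1)$ special vertices, and at most $3(m-1)$ edges leave them. If $v$ is not special and its two edges are $av$ and $vb$, then $T[av]=[v]=[vb]$. In particular some vertex is special, since otherwise a power of $T$ would be the identity on a cylinder. Cutting the graph at the special vertices gives the towers in (1).
\end{proof}

Fix a non-principal ultrafilter $\mathcal U$ on $\mathbb N$. From now on, limits in $n$ are taken along $\mathcal U$, and assertions about sequences are required to hold only for a set of $n$ belonging to $\mathcal U$. Thus a sequence with values in a finite set may be treated as constant. We regard real sequences as elements of the additive group ${}^*\R=\R^{\mathbb N}/\mathcal U$.

\begin{defi}
Let $M_n\to\infty$ be given. A sequence of words $(w_n)$ is \textit{tall} if there is a constant $C$ such that $|w_n|\leq CM_n$ and $R(w_n)\geq M_n/C$.
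\end{defi}

We will usually suppress the index $n$.

\begin{lem}\label{lem:subdivide}
If $w$ is tall and $|w|\leq N=O(M)$, then $[w]$ is the union of a bounded number of cylinders of length $N$.
\end{lem}
\begin{proof}
For each $a$, at most $1+N/R(w)$ of the points $T^{-i}\beta_a$ with $0\leq i<N$ belong to $[w]$.
\end{proof}

\begin{prop}\label{prop:fg}
The widths of all tall sequences generate a finitely generated subgroup $\Gamma$ of ${}^*\R$, of rank at most $m$.
\end{prop}
\begin{proof}
\textit{Step 1.} Let $v$ be tall. We claim that there is a finitely generated group $\Gamma_v$ containing the width of every sequence $w$ of length $O(M)$ in which $v$ occurs as a subword.

Let $J=[v]$. The first return map $T_J$ is an exchange of at most $m+2$ intervals \cite[Chapter~5]{CFS}. For each $a$ such that the orbit of $\beta_a$ meets $J$, choose $y_a=T^k\beta_a\in J$ with $|k|$ minimal. Let $\Gamma_v$ be generated by the translation amounts of $T_J$, the points $y_a$, and the right endpoint of $J$. Suppose that $x=T^k\beta_a\in J$ with $k=O(M)$. Then $x=T_J^i(y_a)$ with $|i|\leq2|k|/R(v)$. Since $i$ is bounded, $x\in\Gamma_v$.

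If $v$ occurs in $w$ at position $i$, then $T^i[w]$ is a subinterval of $J$ whose left endpoint has the form just considered. The intervals $T^i[w']$ with $|w'|=|w|$ partition $[0,1)$. So the right endpoint of $T^i[w]$ either has this form as well or is the right endpoint of $J$. Hence $\lambda(w)\in\Gamma_v$.

\textit{Step 2.} We construct a finite list of tall sequences. Let $N=\lceil M\rceil$. Fix $0\leq a<m$, let $z$ be the name of $\beta_a$, and let $\mathcal B$ be one of the two integer intervals $[0,N)$ and $[-N,0)$. Let $q$ be the least period of the word $z_{\mathcal B}$.

If $\lim q/M>0$, then $z_{\mathcal B}$ is tall, and we put it on the list.

Suppose instead that $q=o(M)$. Let $r^+$ be the least $r>\max\mathcal B$ with $z_r\neq z_{r-q}$. Let $r^-$ be the greatest $r<\min\mathcal B$ with $z_r\neq z_{r+q}$. We put each of the words
$$z_{[\min\mathcal B,\,r^+]},\qquad z_{[r^-,\,\max\mathcal B]}$$
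on the list, provided that it exists and has length $O(M)$. These words are tall. Indeed, the first one has period $q$ once its last letter is removed. If it had a period $p\leq N-q$, we would obtain
$$z_{r^+}=z_{r^+-p}=z_{r^+-p-q}=z_{r^+-q},$$
which is false. So its least period exceeds $N-q$. The second word is treated symmetrically.

\textit{Step 3.} Let $w$ be tall. By Lemma \ref{lem:subdivide}, $\lambda(w)$ is the sum of boundedly many widths $\lambda(w')$, where $w'$ begins with $w$ and $|w'|=|w|+2N$. If $t\leq2N$ is a period of $w'$, then $w$ occurs in $w'$ at positions $0$ and $t$, so $t\geq R(w)$. Thus the least period of $w'$ is at least a constant multiple of $M$.

The left endpoint of $[w']$ is some $T^{-i}\beta_a$ with $0\leq i<|w'|$. Hence $w'=z_{\mathcal W}$, where $z$ is the name of $\beta_a$ and $\mathcal W$ is an integer interval of length greater than $2N$ containing $0$. This interval contains one of the two blocks $\mathcal B$. If $z_{\mathcal B}$ is on the list, then $w'$ contains a word from the list. Otherwise $q=o(M)$, so $q$ is not a period of $w'$. Then $z_r\neq z_{r-q}$ for some $r$ with $r,r-q\in\mathcal W$, and these two indices are not both in $\mathcal B$. It follows that $r^+$ or $r^-$ exists and lies in $\mathcal W$, and again $w'$ contains a word from the list.

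By Step 1, $\Gamma$ is contained in the sum of the groups $\Gamma_v$ over the finite list. So $\Gamma$ is generated by the widths of finitely many tall sequences. Subdivide their cylinders into cylinders of a common length $O(M)$. Lemmas \ref{lem:subdivide} and \ref{lem:towers}(2) then place $\Gamma$ inside a group with $m$ generators.
\end{proof}

\begin{cor}\label{cor:limits}
Let $(B_n)$ be any sequence of positive numbers, and consider the finite limits $\lim B_n\lambda(w_n)$, where $(w_n)$ is tall.
\begin{enumerate}[(1)]
\item These limits lie in a finitely generated subgroup $\Lambda$ of $\R$, of rank at most $m$.
\item For each $K>0$ there are finitely many positive numbers $\lambda_1,\dots,\lambda_l$ such that every such limit with $|w_n|\leq KM_n$ is a non-negative integer combination of them.
\end{enumerate}
\end{cor}
\begin{proof}
The elements $\gamma\in\Gamma$ for which $\lim B_n\gamma_n$ is finite form a subgroup, and the limit is a homomorphism on it. Let $\Lambda$ be the image. For (2), the words of length $\lceil KM_n\rceil$ have at most $3m$ different widths, by Lemma \ref{lem:towers}(1). Multiply these widths by $B_n$, and let the $\lambda_i$ be those of the limits which are finite and nonzero. Now apply Lemma \ref{lem:subdivide}.
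\end{proof}

\section{Slowly Varying Functions}

Throughout this section $n$ is fixed, $\rho$ is a flow on $(Z,\nu)$ which does not have discrete spectrum, and $\pi_j:X\to Z$, for $|j|\leq n$, are factor maps with
$$\pi_j\circ\varphi_t=\rho_{s^jt}\circ\pi_j.$$
Equivalently, $\pi_j$ intertwines the flow $\varphi^{(s^{-j})}$ with $\rho$. Note that $\rho$ is ergodic. The letters $c$ and $C$ denote positive absolute constants, which may change from line to line. In particular, they do not depend on $n$ or $\rho$. Norms are $L^2$ norms unless otherwise indicated.

Write $U_tf=f\circ\rho_t$, and define the spectral measure $\sigma_f$ by $\langle U_tf,f\rangle=\int e^{it\xi}\,d\sigma_f(\xi)$. For $\kappa\in C_c^\infty(\R)$, let $\kappa*f=\int\kappa(t)U_tf\,dt$ and $\hat\kappa(\xi)=\int\kappa(t)e^{it\xi}\,dt$. Then $\sigma_{\kappa*f}=|\hat\kappa|^2\sigma_f$. We say that $\kappa*f$ is obtained from $f$ by the \textit{multiplier} $\hat\kappa$.

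Fix a smooth even probability density $\eta$ supported in $[-\frac12,\frac12]$. Its transform $\hat\eta$ is a real Schwartz function, with $|\hat\eta|\leq1$ everywhere and $\hat\eta\geq\frac12$ on $[-2,2]$. If $P$ is a polynomial and $\zeta=(\xi-\omega)/r$, then $P(\zeta)\hat\eta(\zeta)$ is the multiplier of a kernel supported in $[-1/r,1/r]$.

\begin{defi}
For $p=(x,u)\in X$ with $x\in I_a$, let $\lab(p)=(a,u)$. A bounded Borel function $g$ on $X$ is \textit{$L$-local} if $g(p)$ depends only on the labels $\lab(\varphi_tp)$ with $|t|\leq L$.

An \textit{$L$-approximation} of $f\in L^2(Z)$ is a family $(g_j)_{|j|\leq n}$ in which $g_j$ is $s^{-j}L$-local. Its \textit{error measure} is $\tau=\sum_j\sigma_{f\circ\pi_j-g_j}$, where the $j^{\text{th}}$ spectral measure is taken with respect to $\varphi^{(s^{-j})}$. Its \textit{error} is $\tau(\R)=\sum_j\|f\circ\pi_j-g_j\|^2$.
\end{defi}

Distinct points have distinct names. Otherwise the points with some given name would form an interval of positive length, which a power of $T$ would translate onto itself. Consequently local functions are dense in $L^2(X)$, and every $f$ has approximations with arbitrarily small error.

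If $\kappa$ is supported in $[-L',L']$, then convolving each $g_j$ with $\kappa$ along $\varphi^{(s^{-j})}$ gives an $(L+L')$-approximation of $\kappa*f$, with error measure $|\hat\kappa|^2\tau$. The convolved functions are smooth along every orbit.

The difficulty is that $\kappa*f$ may be very small, so that the error has to be small in comparison. The following pigeonhole argument finds a scale at which this happens. Let $W(\zeta)=\min(\zeta^2,\zeta^{-2})$, and note that
\begin{equation}\label{eq:W}
\zeta^{2i}\hat\eta(\zeta)^2\leq CW(\zeta)\qquad(i=1,2,3).
\end{equation}

\begin{lem}\label{lem:annulus}
Let $\sigma,\sigma'$ be finite measures on $\R$, let $\omega\in\R$, and put $\mathcal A_r=\{\xi:r\leq|\xi-\omega|<2r\}$. Let $\mathcal R$ be a subset of $\{2^ir_0:i\in\Z\}$, where $r_0>0$, and suppose that $\sigma(\bigcup_{r\in\mathcal R}\mathcal A_r)\geq\delta>0$. Then there is $r\in\mathcal R$ with $\sigma(\mathcal A_r)>0$ and
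$$\int W\Big(\frac{\xi-\omega}{r}\Big)\,d\sigma'(\xi)\leq\frac{3\sigma'(\R)}{\delta}\,\sigma(\mathcal A_r).$$
\end{lem}
\begin{proof}
We have $\sum_{i\in\Z}W(2^i\zeta)\leq3$ for every $\zeta$. Summed over $r\in\mathcal R$, the left sides total at most $3\sigma'(\R)$ and the right sides total at least $3\sigma'(\R)$.
\end{proof}

We first construct two independent functions concentrated near a single frequency. This is the only place where continuous spectrum is used.

\begin{lem}\label{lem:two}
Let $0<\varepsilon\leq1$. There are arbitrarily large $L$ for which one can find $\omega\in\R$ and orthonormal $F_1,F_2\in L^2(Z)$ such that each $F_i$ satisfies $\int(\xi-\omega)^2\,d\sigma_{F_i}\leq C/L^2$ and has a $CL$-approximation with error at most $C\varepsilon$.
\end{lem}
\begin{proof}
Let $f$ be a unit vector with non-atomic spectral measure. For every sufficiently large $L_1$, it has an $L_1$-approximation whose error measure $\tau_0$ has mass at most $\varepsilon$. Put $e_{\omega}(\xi)=\hat\eta(L_1(\xi-\omega))$. Consider the inequality
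$$\int L_1^2(\xi-\omega)^2e_\omega^2\,d\sigma_f+\frac1\varepsilon\int e_\omega^2\,d\tau_0\leq C\int e_\omega^2\,d\sigma_f.$$
By Fubini's theorem it holds after integration over $\omega\in\R$. So it holds for some $\omega=\omega_1$ at which the right side is positive. Apply the multiplier $e_{\omega_1}$ and normalize. We obtain a unit vector $F$ whose spectral measure $\sigma$ is non-atomic and satisfies $\int(\xi-\omega_1)^2\,d\sigma\leq C/L_1^2$. It has a $2L_1$-approximation whose error measure $\tau$ has mass at most $C\varepsilon$.

Let $r_0$ be the least radius of a closed interval of $\sigma$-measure at least $\frac1{10}$, and let $\omega$ be the center of such an interval. Because $\sigma$ is non-atomic, $r_0>0$ and no interval of radius $r_0$ has measure more than $\frac1{10}$. Hence $\sigma\{|\xi-\omega|<2r_0\}\leq\frac15$. By Chebyshev's inequality, some interval of radius $C_1/L_1$ has measure at least $\frac{19}{20}$, where $C_1$ is absolute. This interval meets $[\omega-r_0,\omega+r_0]$, and $r_0\leq C_1/L_1$, so it lies within $3C_1/L_1$ of $\omega$. Thus the sets $\mathcal A_r$ with $r=2^ir_0$, $i\geq1$ and $r\leq3C_1/L_1$ have total measure at least $\frac12$.

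Apply Lemma \ref{lem:annulus} to these radii, with $\sigma'=\sigma+\tau/\varepsilon$. For the resulting $r$, write $\alpha=\sigma(\mathcal A_r)$, $\zeta=(\xi-\omega)/r$ and $L=1/r$. Then $L\geq cL_1$, and
\begin{equation}\label{eq:selected}
\int W(\zeta)\,d\sigma\leq C\alpha,\qquad\int W(\zeta)\,d\tau\leq C\varepsilon\alpha,\qquad\sigma\{|\zeta|\leq\tfrac12\}\geq\tfrac1{10}.
\end{equation}

Let $\tilde F_1$ be obtained from $F$ by the multiplier $\hat\eta(\zeta)$. Then $\|\tilde F_1\|^2\geq\frac1{40}$. Let
$$b=\|\tilde F_1\|^{-2}\int\zeta\,\hat\eta(\zeta)^2\,d\sigma,$$
and let $\tilde F_2$ be obtained from $F$ by the multiplier $(\zeta-b)\hat\eta(\zeta)$. By the choice of $b$, the two vectors are orthogonal. The Cauchy--Schwarz inequality, \eqref{eq:W} and \eqref{eq:selected} give $b^2\leq C\alpha\leq C$.

We claim that $\|\tilde F_2\|^2\geq c\alpha$. If $|b|\leq\frac34$, then $|\zeta-b|\geq\frac14$ on $\mathcal A_r$. Otherwise $|\zeta-b|\geq\frac14$ on $\{|\zeta|\leq\frac12\}$, a set of measure at least $\frac1{10}\geq\frac{\alpha}{10}$. Since $\hat\eta(\zeta)\geq\frac12$ on both sets, the claim follows.

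By \eqref{eq:W} we have $(\zeta-b)^2\hat\eta^2\leq CW+2b^2$ and $\zeta^2(\zeta-b)^2\hat\eta^2\leq CW$. So the induced approximation of $\tilde F_2$ has error at most $C\varepsilon\alpha$, and $\int\zeta^2\,d\sigma_{\tilde F_2}\leq C\alpha$. The corresponding bounds for $\tilde F_1$ are $C\varepsilon$ and $C$. Both approximations are $(2L_1+L)$-approximations, and $2L_1+L\leq CL$. It remains to put $F_i=\tilde F_i/\|\tilde F_i\|$.
\end{proof}

Taking a modulus removes the frequency $\omega$.

\begin{lem}\label{lem:modulus}
Let $\varepsilon$ and $L$ be as in Lemma \ref{lem:two}. There is a real function $H\in L^2(Z)$ with
$$\|H\|\leq2,\qquad\operatorname{Var}(H)\geq\frac1{400},\qquad\int\xi^2\,d\sigma_H\leq\frac{C}{L^2},$$
which has a real $CL$-approximation with error at most $C\varepsilon$.
\end{lem}
\begin{proof}
Let $F$ be one of $F_1$, $F_2$, $F_1+F_2$, $F_1+iF_2$, and let $H=|F|$. The moduli of the functions approximating $F$ approximate $H$, with no larger error. Moreover,
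$$\|U_tH-H\|\leq\|U_tF-e^{i\omega t}F\|\leq C|t|/L.$$
Dividing by $|t|$ and using Fatou's lemma gives the bound on $\int\xi^2\,d\sigma_H$.

Suppose that all four choices of $H$ have variance less than $\delta^2$, where $\delta=\frac1{20}$. Then in each case $|F|$ is within $2\delta$ of the constant $\|F\|$ in $L^2$, and so $|F|^2$ is within $6\delta$ of $\|F\|^2$ in $L^1$. By polarization, the real and imaginary parts of $F_1\overline{F_2}$ have $L^1$ norm at most $9\delta$ each. Hence $\int|F_1||F_2|\leq0.9$. On the other hand,
$$\int|F_1||F_2|=1-\tfrac12\big\||F_1|-|F_2|\big\|^2\geq1-8\delta^2=0.98.$$
This contradiction shows that one of the four choices works.
\end{proof}

The function $H$ may vary much more slowly than the scale $L$. A second use of Lemma \ref{lem:annulus} finds a scale at which it does vary.

\begin{prop}\label{prop:slow}
Let $0<\varepsilon\leq1$. There are arbitrarily large $M$ for which one can find real functions $G,\dot G\in L^2(Z)$, and real $Cs^{-j}M$-local functions $g_j$ on $X$ for $|j|\leq n$, with the following properties. Each $g_j$ is smooth along orbits, and if $D$ denotes $s^{-j}M$ times differentiation along $\varphi$, then
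\begin{enumerate}[(1)]
\item $\|G\|+\|\dot G\|\leq C$ and $\|\dot G\|\geq\frac12$;
\item $\|g_j\|+\|Dg_j\|+\|D^2g_j\|\leq C$;
\item $\|g_j-G\circ\pi_j\|+\|Dg_j-\dot G\circ\pi_j\|\leq C\sqrt\varepsilon$.
\end{enumerate}
\end{prop}
\begin{proof}
Take $H$ from Lemma \ref{lem:modulus}, and let $\tau$ be the error measure of its approximation. Since $\rho$ is ergodic, $\sigma_H(\R\setminus\{0\})=\operatorname{Var}(H)$. Chebyshev's inequality then gives $\sigma_H\{0<|\xi|\leq C/L\}\geq c$. Apply Lemma \ref{lem:annulus} with $\omega=0$, $\sigma=\sigma_H$ and $\sigma'=\sigma_H+\tau/\varepsilon$, using all radii $2^i\leq C/L$. For the resulting $r$, put $M=1/r$, $\zeta=\xi/r$ and $\alpha=\sigma_H(\mathcal A_r)$. Then $M\geq cL$, and
$$\int W(\zeta)\,d\sigma_H\leq C\alpha,\qquad\int W(\zeta)\,d\tau\leq C\varepsilon\alpha.$$

Let $G$, $\dot G$, $\ddot G$ be obtained from $H$ by the multipliers $\alpha^{-1/2}(i\zeta)^k\hat\eta(\zeta)$ with $k=1,2,3$. Their kernels are real. Let $(g_j)$ be the induced approximation of $G$. The operator $D$ is $M$ times differentiation along $\varphi^{(s^{-j})}$, so it corresponds to the multiplier $i\zeta$. Therefore $(Dg_j)$ and $(D^2g_j)$ are the induced approximations of $\dot G$ and $\ddot G$. By \eqref{eq:W}, the three functions have norm at most $C$ and the three errors are at most $C\varepsilon$. Finally,
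$$\|\dot G\|^2\geq\alpha^{-1}\int_{\mathcal A_r}\zeta^4\hat\eta(\zeta)^2\,d\sigma_H\geq\tfrac14.\qedhere$$
\end{proof}

\section{Proof of Theorem \ref{thm:main}}

For each $n$, apply Proposition \ref{prop:slow} with $\varepsilon=1/n$ to the flow supplied by the hypothesis of the theorem. We obtain $M_n\geq n$ and functions $G_n$, $\dot G_n$, $g_{n,j}$. Tall sequences are defined with respect to these $M_n$.

Fix $j\in\Z$ for the moment. For $n\geq|j|$, write $g=g_{n,j}$ and $L=s^{-j}M_n$. The value $g(x,u)$ depends only on $u$ and on the letters $z_i(x)$ with $|i|\leq\ell$, where $\ell=\lfloor CL/\min h\rfloor+1$. Apply Lemma \ref{lem:towers} with $N=2\ell+1$, and take the images of the towers under $T^\ell$. This partitions $[0,1)$ into at most $3m$ towers, on each level of which the letters $z_i$ with $|i|\leq\ell$ are constant. We may treat the number of towers as independent of $n$, and we index them by $e$.

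Let $T^\ell[w_e]$ be the base of the tower $e$. The part of $X$ lying over this tower is a flow box
$$X_e=\{\varphi_{Lt}(x,0):x\in T^\ell[w_e],\ 0\leq t<\theta_e\}.$$
We call $t$ the \textit{height} of the point $\varphi_{Lt}(x,0)$. The numbers $\theta_e$ are bounded, since there are at most $mN=O(L)$ levels. On $X_e$, the function $g$ is a smooth function $u_e$ of the height alone, and $Dg$ and $D^2g$ are given by $u_e'$ and $u_e''$. Under $\mu|_{X_e}$, the height has constant density
$$p_e=L\lambda(w_e)$$
on $[0,\theta_e)$. We call $e$ \textit{short} if $\lim\theta_e=0$, and \textit{long} otherwise.

\begin{lem}\label{lem:short}
If $e$ is short, then $\lim\int_{X_e}|Dg|^2\,d\mu=0$.
\end{lem}
\begin{proof}
Write $\psi_t=\varphi_{Lt}$ and fix $0<\delta<1$. Let $Y$ be the set of $p\in X_e$ such that, for some $0<t\leq\delta$, the point $\psi_tp$ lies in $X_e$ and has the same height as $p$. Let $Y'=X_e\setminus Y$.

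If $p\in Y$, then $g$ takes the same value at $p$ and at $\psi_tp$. By Rolle's theorem $Dg$ vanishes at some point in between, so
$$|Dg(p)|^2\leq\delta\int_0^\delta|D^2g(\psi_tp)|^2\,dt.$$
Integrating gives $\int_Y|Dg|^2\,d\mu\leq\delta^2\|D^2g\|^2\leq C\delta^2$.

An orbit segment $(\psi_tp)_{0\leq t\leq\delta}$ meets $Y'$ at most once at each height. It therefore spends time at most $\theta_e$ in $Y'$. By invariance of $\mu$,
$$\delta\int_{Y'}|Dg|^2\,d\mu\leq\theta_e\int\sup_{0\leq t\leq1}|Dg(\psi_tp)|^2\,d\mu(p)\leq2\theta_e\big(\|Dg\|^2+\|D^2g\|^2\big).$$
The right side tends to zero. So the limit in the lemma is at most $C\delta^2$, and $\delta$ is arbitrary.
\end{proof}

Now let $e$ be long. The number of levels of the tower is at least $L\theta_e/\max h$, and it is a lower bound for $R(w_e)$. Since also $|w_e|=O(L)$ and $j$ is fixed, $w_e$ is tall. Put $v_e=\sqrt{p_e}\,u_e$. By Proposition \ref{prop:slow}(2),
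$$\int_0^{\theta_e}\big(v_e^2+(v_e')^2+(v_e'')^2\big)\,dt\leq C.$$
Reparametrize $[0,\theta_e]$ linearly by the interval $[0,\lim\theta_e]$. By the Arzel\`a--Ascoli theorem, the functions $v_e$ then converge in $C^1$, along $\mathcal U$, to a function $\bar v_e$.

When $j=0$, Proposition \ref{prop:slow} gives $\lim\|Dg\|\geq\frac12$. By Lemma \ref{lem:short}, there is a long tower $e_0$ for $j=0$ such that $\bar v_{e_0}$ is not constant. We use this tower to fix the normalizations
$$A_n=p_{e_0}^{-1/2},\qquad B_n=A_n^2M_n,$$
which will be the same for all $j$. For $\chi\in C^1_c(\R\setminus\{0\})$, define
$$\mathcal I(\chi)=\lim\int A_n\,\chi(G_n/A_n)\,|\dot G_n|\,d\nu.$$
This is a normalized count of the crossings of levels by $G_n$, weighted by $\chi$. It does not involve $j$.

\begin{lem}\label{lem:rate}
For each $j\in\Z$ we have
$$\mathcal I(\chi)=s^{-j}\int\chi(y)\sum_e\Big(\lim B_n\lambda(w_e)\Big)\mathcal N_e(y)\,dy$$
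for all $\chi\in C^1_c(\R\setminus\{0\})$. The sum is over the long towers for this $j$ whose limit $\lim B_n\lambda(w_e)$ is finite and nonzero. Each $\mathcal N_e$ is an integrable function with non-negative integer values, independent of $\chi$. For $j=0$ the sum includes $e_0$, and $\mathcal N_{e_0}\geq1$ almost everywhere on a nondegenerate interval.
\end{lem}
\begin{proof}
Let $\Psi(x,x')=A_n\chi(x/A_n)|x'|$. Since $\chi(0)=0$,
$$|\Psi(x,x')-\Psi(y,y')|\leq\|\chi'\|_\infty\big(|x-y|\,|x'|+|y|\,|x'-y'|\big),$$
whatever the value of $A_n$. In particular $|\Psi(x,x')|\leq\|\chi'\|_\infty|x||x'|$, so $\mathcal I(\chi)$ is finite. The map $\pi_j$ preserves measure. Proposition \ref{prop:slow}(3) and the Cauchy--Schwarz inequality therefore give
$$\mathcal I(\chi)=\sum_e\lim\int_{X_e}\Psi(g,Dg)\,d\mu.$$
The short towers contribute nothing, by Lemma \ref{lem:short} and the Cauchy--Schwarz inequality.

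For a long tower, let $k=A_n^2p_e=s^{-j}B_n\lambda(w_e)$. Then
$$\int_{X_e}\Psi(g,Dg)\,d\mu=\sqrt k\int_0^{\theta_e}\chi\big(v_e/\sqrt k\big)\,|v_e'|\,dt.$$
The functions $v_e$ and $v_e'$ are uniformly bounded. If $k\to0$, the expression tends to zero because $\chi$ is bounded. If $k\to\infty$, it is eventually zero because $\chi$ vanishes near $0$. If $k\to\bar k\in(0,\infty)$, it tends to $\bar k\int\chi(f)|f'|\,dt$, where $f=\bar v_e/\sqrt{\bar k}$.

Banach's indicatrix formula \cite[Section~3.2]{Federer} states that for a $C^1$ function $f$ on a compact interval, the number $\mathcal N(y)$ of solutions of $f(t)=y$ is an integrable function of $y$, and
$$\int\chi(f)|f'|\,dt=\int\chi(y)\mathcal N(y)\,dy.$$
This gives the stated identity. For $j=0$ and $e=e_0$ we have $k=1$, and $\mathcal N_{e_0}\geq1$ on the range of the non-constant function $\bar v_{e_0}$.
\end{proof}

\noindent\textit{Proof of Theorem \ref{thm:main}.} Let
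$$r_j(y)=\sum_e\Big(\lim B_n\lambda(w_e)\Big)\mathcal N_e(y)$$
be the sum which appears in Lemma \ref{lem:rate} for the index $j$. Since $\mathcal I(\chi)$ does not depend on $j$, we have $r_j=s^jr_0$ almost everywhere. Also $r_0>0$ on a set of positive measure. Choose a point $y$ at which these countably many identities hold, all the numbers $\mathcal N_e(y)$ are finite, and $r=r_0(y)$ is positive. The words $w_e$ are tall, so Corollary \ref{cor:limits}(1) gives
$$s^jr=r_j(y)\in\Lambda\qquad\text{for every }j\in\Z.$$
Thus the ring $\Z[s,s^{-1}]$ is isomorphic, as an additive group, to a subgroup of $\Lambda$. It is therefore finitely generated of rank at most $m$. It follows that $s$ and $s^{-1}$ are algebraic integers of degree at most $m$.

It remains to bound the conjugates. For $j\geq0$ we have $L\leq M_n$, so $|w_e|\leq KM_n$ with $K$ independent of $j$. By Corollary \ref{cor:limits}(2), there are positive numbers $\lambda_1,\dots,\lambda_l$ such that
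$$s^jr=\sum_in_{ij}\lambda_i\qquad(j\geq0),$$
where the $n_{ij}$ are non-negative integers. Let $s'$ be a Galois conjugate of $s$. There is a $\mathbb Q$-linear map $\Phi:r\mathbb Q(s)\to\mathbb C$ with $\Phi(s^jr)=(s')^j$ for all $j$. Extend it $\mathbb Q$-linearly to a space containing the $\lambda_i$. Then
$$|s'|^j\leq\sum_in_{ij}|\Phi(\lambda_i)|\leq\Big(\max_i\frac{|\Phi(\lambda_i)|}{\lambda_i}\Big)\,r\,s^j$$
for all $j\geq0$. Hence $|s'|\leq s$. \qed

\begin{thebibliography}{99}

\bibitem{Bellissard} J. Bellissard, \emph{Gap labelling theorems for Schr\"odinger operators}, in: From Number Theory to Physics, Springer, 1992.

\bibitem{BK} P. Berk and A. Kanigowski, \emph{Spectral disjointness of rescalings of some surface flows}, arXiv:1901.04724.

\bibitem{BU} P. Berk and C. Ulcigrai, \emph{Disjointness of rescalings of smooth area preserving flows on surfaces}, arXiv:2606.10714.

\bibitem{Bosh} M. Boshernitzan, \emph{A unique ergodicity of minimal symbolic flows with linear block growth}, J. Analyse Math. 44 (1984/85), 77--96.

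\bibitem{CE} J. Chaika and A. Eskin, \emph{M\"obius disjointness for interval exchange transformations on three intervals}, arXiv:1606.02357.

\bibitem{CFS} I. P. Cornfeld, S. V. Fomin and Ya. G. Sinai, \emph{Ergodic Theory}, Springer, 1982.

\bibitem{DR} A. I. Danilenko and V. V. Ryzhikov, \emph{On self-similarities of ergodic flows}, arXiv:1011.0343.

\bibitem{Federer} H. Federer, \emph{Geometric Measure Theory}, Springer, 1969.

\bibitem{FL} K. Fr\k{a}czek and M. Lema\'nczyk, \emph{On the self-similarity problem for ergodic flows}, Proc. London Math. Soc. 99 (2009), 658--696.

\bibitem{Fried} D. Fried, \emph{Growth rate of surface homeomorphisms and flow equivalence}, Ergodic Theory Dynam. Systems 5 (1985), 539--563.

\bibitem{GP} M. Guenais and F. Parreau, \emph{Valeurs propres de transformations li\'ees aux rotations irrationnelles et aux fonctions en escalier}, arXiv:math/0605250.

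\bibitem{Kulaga} J. Ku{\l}aga, \emph{On the self-similarity problem for smooth flows on orientable surfaces}, arXiv:1011.6166.

\bibitem{Queffelec} M. Queff\'elec, \emph{Substitution Dynamical Systems: Spectral Analysis}, 2nd ed., Lecture Notes in Math. 1294, Springer, 2010.

\bibitem{Solomyak} B. Solomyak, \emph{Dynamics of self-similar tilings}, Ergodic Theory Dynam. Systems 17 (1997), 695--738.

\end{thebibliography}

\end{document}
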